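\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\dev}{dev}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Hausdorff convergence of the Wulff droplet]{Density estimates and Hausdorff convergence of the Wulff droplet of the canonical Ising ensemble in dimension three and higher}
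\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the Ising model on a torus of side $L$ in dimension $d\geq3$, at any temperature below the critical one, with the magnetization fixed so that a droplet forms. The droplet is known to converge to the Wulff shape in $L^1$. We show that it converges in the Hausdorff distance. This follows from a density estimate that rules out hairs on all scales above $\ln L$. At low temperature we obtain that there is exactly one Peierls contour of more than logarithmic size and that it is uniformly close to the boundary of the Wulff shape. This extends the geometric part of the Dobrushin--Koteck\'y--Shlosman theorem beyond the plane. The main step is to show that flipping one more spin changes the canonical partition function by a factor $1+O(1/L)$. For this we combine reflections with the conditional local limit argument that Kwon and Menz used for the equivalence of ensembles in one dimension.
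\end{abstract}

\maketitle

\section{Introduction}

This article is about phase separation. If a system below its critical temperature is forced to have a density between the densities of its two phases, then a droplet of one phase appears inside the other. According to Wulff, the shape of the droplet minimizes the surface free energy at given volume. A basic task of statistical mechanics is to derive this picture from a microscopic model. \\

We study the nearest-neighbor Ising model on the discrete torus $\T_L=(\Z/L\Z)^d$ at an inverse temperature $\beta>\beta_c$. The grand canonical ensemble (gce) is the measure
\[
\mu(\sigma)=\frac1Z\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y\Big),\qquad \sigma\in\{-1,+1\}^{\T_L}.
\]
Let $N$ be the number of minus spins. The canonical ensemble (ce) is $\mu_n=\mu(\,\cdot\mid N=n)$. We choose $n$ such that the magnetization lies strictly between $-m^*$ and $m^*$, where $m^*$ is the spontaneous magnetization. The two ensembles are then not equivalent. \\

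In the plane the ce is understood in microscopic detail. After the work of Minlos and Sinai~\cite{MS67}, Dobrushin, Koteck\'y and Shlosman~\cite{DKS92} proved the following on the torus at low temperature. There is exactly one large contour, it is close to the boundary of the Wulff shape in the Hausdorff distance, and all other contours have logarithmic size. Ioffe and Schonmann~\cite{IS98} reached all $\beta>\beta_c$; see also~\cite{Pfi91,BCK03}. \\

For $d\geq3$ the Wulff construction is due to Cerf~\cite{Cer00} for percolation, and to Bodineau~\cite{Bod99} and Cerf and Pisztora~\cite{CP00} for the Ising model. By~\cite{Bod05,Bod06} it holds for all $\beta>\beta_c$. These are $L^1$ theorems: they identify the droplet up to a volume $o(L^d)$. They allow the droplet to carry hairs that cross the whole system, and they allow further droplets of any mesoscopic size. The reason is that probabilities are only known up to factors $\exp(o(L^{d-1}))$, whereas a hair of length $L$ costs $\exp(-O(L))$. Obtaining the microscopic picture for $d\geq 3$ has been an open problem since then; see the discussions in~\cite{BIV00,Cer06} and, for the related question of facets, \cite{BSS05}. Later progress on the ordered regime, such as~\cite{DGR20,GPPS26}, concerns the pure phases. As far as we know, hairs of macroscopic length had not been excluded at any positive temperature. \\

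We solve this problem on the torus. For all $d\geq3$ and $\beta>\beta_c$, the droplet and the surrounding phase both converge in the Hausdorff distance (Theorem~\ref{t_hausdorff}), and neither has hairs longer than $K\ln L$ (Theorem~\ref{t_density}). These results are stated for Fortuin--Kasteleyn clusters, because in high dimensions both signs may percolate within one phase. At low temperature we also obtain the classical statement on Peierls contours (Theorem~\ref{t_contour}). \\

Our starting point is the method of Kwon and Menz~\cite{KM19}, who transferred the decay of correlations from the gce to the ce of one-dimensional systems. They express canonical quantities through grand canonical ones and ratios of probabilities of the constraint. They control these ratios by a local limit argument, in which independence is created by freezing all spins outside a sublattice. The last device goes back to Dobrushin and Tirozzi~\cite{DT77}. We use the same two steps to transfer Peierls estimates instead of covariance estimates. \\

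The obstacle is that the method begins by choosing an external field that makes the constraint typical, and at phase coexistence there is no such field. We therefore apply it only to the spins that are not frozen. The constraint acts on them like a random field. Large deviation bounds show that this field is $O(L^{-1/2})$, which is not enough. To improve the bound we reflect one half of the torus onto the other. By reflection positivity~\cite{FILS78}, this shows that $-\ln\mu(N=n)$ is almost concave in $n$, and it follows that the field is $O(L^{-1})$ (Theorem~\ref{t_ratio}). Hutchings~\cite{Hut97} used reflections in a similar way to prove the concavity of least areas. \\

Theorem~\ref{t_ratio} says that the constraint only costs a small volume term. From there we follow the route of geometric measure theory. A minimizer with a volume constraint is an almost minimizer without it~\cite{GMT83}, almost minimizers satisfy De Giorgi's density estimates (see~\cite{Mag12}), and density estimates turn $L^1$ convergence into uniform convergence~\cite{CC95}. Our comparison argument is carried out on the blocks of Pisztora~\cite{Pis96}. \\

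Some questions remain open:
\begin{itemize}
\item Our reflections need periodic boundary conditions and an even side length. Do the results hold in a box with plus boundary conditions?
\item We obtain no rate for the Hausdorff distance. What is its true order?
\item Near the critical temperature, can further clusters of more than logarithmic diameter hide in the interface?
\end{itemize}

The article is organized as follows. Section~\ref{s_setting} contains the setting and the main results, and Section~\ref{s_aux} collects auxiliary lemmas. We prove Theorem~\ref{t_ratio} in Section~\ref{s_ratio}, Theorem~\ref{t_density} in Section~\ref{s_density}, and Theorems~\ref{t_hausdorff} and~\ref{t_contour} in Section~\ref{s_shape}.

\section*{Conventions and Notation}

\begin{itemize}
\item Throughout, $d\geq3$, $\beta>\beta_c$ and $\alpha=(d-1)/d$. The side length $L$ is even and sufficiently large.
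\item Constants $0<c,C<\infty$ may depend on $d$, $\beta$ and the droplet volume $\lambda$, but not on $L$ or $n$. They may change from line to line. Constants $c_d$ depend only on $d$.
\item Distances and diameters refer to the maximum norm, and $d_H$ is the Hausdorff distance.
\item $B(x,R)$ is the set of sites within distance $R$ of $x$, and $M(x,R)$ is the average of the spins in $B(x,R)$.
\item $\T=(\R/\Z)^d$. A box in $\T$ is a product of arcs.
\end{itemize}

\section{Setting and main results}\label{s_setting}

We write
\[
Q(n)=\mu(N=n),\qquad F(n)=-\ln Q(n).
\]
Up to normalization these are the partition function and the free energy of the ce.

\begin{definition}[Edwards--Sokal coupling]
Given $\sigma$ with law $\mu$, open each edge whose endpoints have equal spins independently with probability $1-e^{-2\beta}$, and close all other edges. Let $\omega$ be the resulting edge configuration, let $\PP$ be the joint law, and set $\PP_n=\PP(\,\cdot\mid N=n)$. A \emph{cluster} is a connected component of the graph of open edges.
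\end{definition}

Under $\PP$, the configuration $\omega$ has the FK-Ising law, and given $\omega$ the clusters carry independent uniform spins (see~\cite{Gri06}). The spin marginal of $\PP_n$ is the ce. \\

Let $\tau$ be the surface tension and $\mathcal W(E)=\int_{\partial^*E}\tau(\vec n)\,d\mathcal H^{d-1}$ the surface free energy of a set $E$. The Wulff shape $W_\lambda$ minimizes $\mathcal W$ among the subsets of $\R^d$ of volume $\lambda$. It is a convex body, symmetric about the origin. Let $\lambda_0\leq\frac12$ be the largest number such that for all $\lambda<\lambda_0$ the following holds: $W_\lambda\subset(-\frac12,\frac12)^d$, and the translates of $W_\lambda$ are the only minimizers of $\mathcal W$ among the subsets of $\T$ of volume $\lambda$. One has $\lambda_0>0$; this is the droplet regime of~\cite{BIV00}.

We fix $\lambda\in(0,\lambda_0)$ and set
\[
w=\mathcal W(W_\lambda),\qquad \nu=\frac{1-m^*(1-2\lambda)}2,\qquad \cI(\delta)=\{n\in\Z:\ |n-\nu L^d|\leq\delta L^d\}.
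\]
Let $\sigma^L:\T\to\{-1,+1\}$ be equal to $\sigma_x$ on $x/L+[0,1/L)^d$. We compare it with the droplet profile $\phi=m^*(1-2\cdot\one_{W_\lambda})$ by means of
\[
\|f\|=\sup_{\text{boxes }B}\Big|\int_Bf\Big|,\qquad \dev(\sigma)=\min_{a\in\T}\|\sigma^L-\phi(\cdot-a)\|.
\]

We use the following form of the known Wulff construction. It is a consequence of the surface order large deviation bounds and the exponential tightness proved on the torus in~\cite[Part 2]{BIV00}, following~\cite{Bod99,CP00}. The assumptions made there hold for all $\beta>\beta_c$ by~\cite{Bod05,Bod06}.

\begin{theorem}[$L^1$ Wulff construction]\label{t_known}
For every $\eps>0$,
\begin{equation}\label{e_lower}
\liminf_{L\to\infty}L^{1-d}\ln\mu(\|\sigma^L-\phi\|\leq\eps)\geq-w,
\end{equation}
and there is $\kappa>0$ such that for large $L$
\begin{equation}\label{e_upper}
\mu\big(N\in\cI(\kappa),\ \dev(\sigma)\geq\eps\big)\leq\exp(-(w+\kappa)L^{d-1}).
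\end{equation}
\end{theorem}

Theorem~\ref{t_known} determines $F$ up to errors $o(L^{d-1})$. Our first result controls its increments down to a single spin.

\begin{theorem}[Ratios of canonical partition functions]\label{t_ratio}
There are $\delta>0$ and $C$ such that for large $L$
\begin{equation}\label{e_ratio}
Q(n+u)\leq\exp(C|u|/L)\,Q(n)\qquad\text{for all }n\in\cI(\delta)\text{ and }u\in\Z.
\end{equation}
\end{theorem}

\begin{remark}
The order $1/L$ cannot be improved, because $F$ varies by order $L^{d-1}$ over an interval of length of order $L^d$.
\end{remark}

The second result says that a large cluster is accompanied, at each of its points and on every scale above $\ln L$, by a positive fraction of its own phase.

\begin{theorem}[Density estimate]\label{t_density}
There are $\delta,c>0$ and $K$ such that for large $L$ and $n\in\cI(\delta)$ the following holds with $\PP_n$-probability at least $1-1/L$. For every site $x$ whose cluster has diameter at least $K\ln L$,
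\[
\sigma_x\,M(x,R)\geq-m^*+c\qquad\text{for all }K\ln L\leq R\leq cL.
\]
\end{theorem}

We now state the main result of the article.

\begin{theorem}[Hausdorff convergence of the droplet]\label{t_hausdorff}
There is $K$ with the following property. Let $n=n(L)$ satisfy $n/L^d\to\nu$ and let $\eps>0$. With $\PP_n$-probability tending to one, there are a translate $W$ of $W_\lambda$, a cluster $\mathcal C^-$ with spin $-1$ and a cluster $\mathcal C^+$ with spin $+1$ such that
\[
d_H(\mathcal C^-/L,\ W)\leq\eps,\qquad d_H(\mathcal C^+/L,\ \T\setminus W)\leq\eps,
\]
and every other cluster of diameter at least $K\ln L$ lies within distance $\eps L$ of $L\,\partial W$.
\end{theorem}

A \emph{contour} is a connected component of the union of the closed plaquettes that are dual to edges with unequal spins.

\begin{theorem}[A single large contour]\label{t_contour}
There is $\beta_0=\beta_0(d)$ such that for $\beta\geq\beta_0$ there is $K$ with the following property. Let $n/L^d\to\nu$ and $\eps>0$. With $\mu_n$-probability tending to one, exactly one contour $\gamma$ has diameter at least $K\ln L$, and
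\[
\min_{a\in\T}\,d_H(\gamma/L,\ a+\partial W_\lambda)\leq\eps .
\]
\end{theorem}

The results depend on each other as follows. Theorem~\ref{t_ratio} is proved for the spins alone. It allows us to make local changes to a configuration of the ce, and this gives Theorem~\ref{t_density}. Theorems~\ref{t_hausdorff} and~\ref{t_contour} then follow by comparing the density estimate with Theorem~\ref{t_known}.

\section{Auxiliary Lemmas}\label{s_aux}

The first lemma passes from Theorem~\ref{t_known} to an exact constraint.

\begin{lemma}\label{l_exact}
\begin{enumerate}
\item[(a)] There is $C$ such that for every small $\delta>0$, large $L$ and $n\in\cI(\delta)$, one has $F(n)\leq(w+C\delta^\alpha)L^{d-1}$.
\item[(b)] For every $\eps>0$ there is $\delta>0$ such that $\mu_n(\dev(\sigma)\geq\eps)\leq1/L$ for large $L$ and $n\in\cI(\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l_exact}]
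Fix lattice cubes $B^-$ inside and $B^+$ outside $LW_\lambda$, both of side $\lceil(4\delta/m^*)^{1/d}L\rceil$. If $\|\sigma^L-\phi\|\leq\delta$, then
\[
|N-n|\leq2\delta L^d\qquad\text{and}\qquad\pm\sum_{x\in B^\pm}\sigma_x\geq2\delta L^d.
\]
Flip the spins of $B^+$ (if $N<n$) or of $B^-$ (if $N>n$) one at a time in lexicographic order. Each flip changes $N$ by one, so we reach $N=n$, and there we stop. The flipped set is a union of at most $d$ boxes. Hence the weight of the configuration drops by a factor of at most $\exp(C\delta^\alpha L^{d-1})$. The map is at most $2L^d$-to-one, so (a) follows from~\eqref{e_lower}. Dividing~\eqref{e_upper} by $Q(n)$ gives (b).
\end{proof}

The next statement is Pisztora's coarse graining~\cite[Theorems 1.2 and 3.1]{Pis96}. It holds for all $\beta>\beta_c$ by~\cite{Bod05,Bod06}.

\begin{lemma}\label{l_pisztora}
For every $\eps>0$ there is $\ell$ with the following property. Let $D$ be a lattice box with sides between $t$ and $2t$, and condition $\PP$ on arbitrary states of the edges at distance more than $t/10$ from $D$. Then, with probability tending to one uniformly as $t\to\infty$, the restriction of $\omega$ to $D$ satisfies:
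\begin{enumerate}
\item[(a)] One cluster touches all faces of $D$, and no other cluster has diameter at least $t/10$.
\item[(b)] This cluster has between $(m^*-\eps)|D|$ and $(m^*+\eps)|D|$ sites. The other clusters with more than $\ell$ sites cover at most $\eps|D|$ sites.
\end{enumerate}
\end{lemma}

Let $r$ be a large constant, to be fixed in Section~\ref{s_cut}. Cut each coordinate circle into arcs of $r$ or $r+1$ sites. The products of these arcs are called \emph{blocks}. They form a discrete torus, in which we measure distances between blocks. Two blocks are \emph{adjacent} if their distance is one, and connectedness of sets of blocks refers to this adjacency. For a set $A$ of blocks, $A^{+j}$ is its $j$-neighborhood, $[A]$ is the set of its sites, and $E(A)$ is the set of edges with both endpoints in $[A]$.

\begin{definition}\label{d_good}
A block $v$ is \emph{good} if the restriction of $\omega$ to $[v]$ has a cluster of diameter at least $r/2$, and the restriction to $[v^{+1}]$ has exactly one such cluster. The latter is the \emph{giant} of $v$. The \emph{cluster of $v$} is the cluster of $\omega$ that contains the giant, and the \emph{spin of $v$} is its spin. A block that is not good is \emph{bad}.

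A block $v$ is \emph{clean} if all blocks of $v^{+2}$ are good, and \emph{dirty} otherwise. For $s=\pm1$, let $\cZ^s$ be the set of blocks that are dirty, or clean with spin $-s$.
\end{definition}

Thus $\cZ^s$ is the region that does not look like the phase $s$. We record three properties.
\begin{enumerate}
\item[(B1)] Adjacent good blocks have the same cluster.
\item[(B2)] A cluster of diameter at least $r$ that meets a good block is the cluster of that block.
\item[(B3)] There is $q=q(r)$, with $q\to0$ as $r\to\infty$, such that for every set $S$ of blocks
\[
\PP\big(\text{all blocks of }S\text{ are bad}\bigm|\omega\text{ outside }E(S^{+2})\big)\leq q^{|S|}.
\]
\end{enumerate}
The first two follow from the definition. For (B3), apply Lemma~\ref{l_pisztora}(a) successively to the blocks of a maximal subset of $S$ with mutual distances at least $5$.

If all blocks of $S$ are dirty, then $S^{+2}$ contains at least $5^{-d}|S|$ bad blocks. By (B3) this has probability at most $(2^{5^d}q^{5^{-d}})^{|S|}$. We take $r$ so large that, by a union bound over paths,
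\begin{equation}\label{e_dirty}
\PP\big(v\text{ lies in a connected dirty set of diameter}\geq h\bigm|\omega\text{ outside }E(v^{+(h+4)})\big)\leq2^{-h}.
\end{equation}

For a finite connected set $Z\subset\Z^d$, let $\hull(Z)$ be the complement of the infinite nearest-neighbor component of $\Z^d\setminus Z$. Let $\partial A$ be the set of points of $A$ with a nearest neighbor outside $A$. We take hulls only of sets of blocks that are small enough to be lifted to $\Z^d$. In the following standard lemma, the connectedness is~\cite[Lemma 2.1]{DP96} (see also~\cite{Tim13}), and the last bound is the Loomis--Whitney inequality.

\begin{lemma}\label{l_hull}
Let $Z$ be finite and connected, and let $A=\hull(Z)$. Then $\partial A\subset Z$, $A=\hull(\partial A)$, and every point of $A^{+1}\setminus A$ is adjacent to $Z$. The sets $\partial A$ and $A^{+1}\setminus A$ are connected, and $|A|^\alpha\leq|\partial A|$.
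\end{lemma}

In particular, there are at most $L^de^{c_dk}$ hulls with $|\partial A|=k$.

Let $1\leq h\leq L/(100r)$. We call a connected component of the dirty blocks \emph{$h$-long} if its diameter is at least $h$, and \emph{$h$-short} otherwise. The \emph{$h$-sea} consists of the blocks that lie neither in an $h$-long component nor in the hull of an $h$-short one. All its blocks are clean.

\begin{lemma}\label{l_sea}
\begin{enumerate}
\item[(a)] A connected set of blocks of diameter at least $h$ that avoids the $h$-long components meets the $h$-sea.
\item[(b)] Two blocks of the $h$-sea that are joined by a path avoiding the $h$-long components have the same cluster.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l_sea}]
Distinct dirty components are not adjacent. So the hulls of two $h$-short components are either nested, or disjoint and not adjacent. Let $A$ be a maximal such hull. Its diameter is less than $h$. By Lemma~\ref{l_hull}, the layer $A^{+1}\setminus A$ is connected and clean, and by maximality it lies in the $h$-sea.

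A connected set that avoids both the $h$-long components and the $h$-sea therefore lies in a single maximal hull. This proves (a). For (b), replace each passage of the path through a maximal hull $A$ by a detour in $A^{+1}\setminus A$, and use (B1).
\end{proof}

\section{Proof of Theorem~\ref{t_ratio}}\label{s_ratio}

Set $\Delta=2L^{d-1}$. The proof rests on two propositions. The first says that $F$ is almost concave, at a resolution of $\Delta$ spins.

\begin{proposition}\label{p_concave}
There is $\delta_0>0$ such that for large $L$, every $n\in\cI(\delta_0)$ and every integer $0\leq u\leq\delta_0L^d$, there is an integer $u'\in[u,u+\Delta]$ with
\[
F(n+u')+F(n-u')\leq2F(n)+C\ln L.
\]
\end{proposition}

The second is the conditional local limit argument. It improves the resolution from $\Delta$ spins to one spin.

\begin{proposition}\label{p_local}
For every $C_1$ there is $C_2$ such that the following holds for large $L$. Suppose that $F(n)\leq C_1L^{d-1}$ and
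\begin{equation}\label{e_stable}
Q(n+u)\leq\exp\big(C_1(|u|+\Delta)/L\big)\,Q(n)\qquad\text{for all }u\in\Z.
\end{equation}
Then $Q(n+u)\geq(1-1/L)\exp(-C_2|u|/L)\,Q(n)$ for all $|u|\leq\Delta$.
\end{proposition}

We first deduce the theorem, and prove the propositions afterwards.

\begin{proof}[Proof of Theorem~\ref{t_ratio}]
By Lemma~\ref{l_exact}(a) we may assume that $F\leq CL^{d-1}$ on $\cI(\delta_0)$. Let $n\in\cI(\delta_0/2)$, and let $n^*$ minimize $F$ on $[n-\Delta,n+\Delta]$.

\medskip\noindent\textbf{Step 1.} We show that
\begin{equation}\label{e_coarse}
F(n+u)\geq F(n^*)-C(|u|+\Delta)/L\qquad\text{for all }u\in\Z.
\end{equation}
We treat $u>0$; the case $u<0$ is symmetric. Set $u_0=u$. As long as $u_j\leq\delta_0L^d/2$, apply Proposition~\ref{p_concave} with center $n+u_j$ and step $u_j$. It gives $u_j'\in[u_j,u_j+\Delta]$, and we set $u_{j+1}=u_j+u_j'$. The point $n+u_j-u_j'$ lies in $[n-\Delta,n]$. Hence $\varphi_j=F(n+u_j)-F(n^*)$ satisfies
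\[
2\varphi_j\geq\varphi_{j+1}-C\ln L.
\]
Let $J$ be the first index with $u_J>\delta_0L^d/2$. Since $u_{j+1}+\Delta\leq2(u_j+\Delta)$, we have $2^J(u+\Delta)\geq\delta_0L^d/2$. Since $F\geq0$, we have $\varphi_J\geq-F(n^*)\geq-CL^{d-1}$. Therefore
\[
\varphi_0\geq2^{-J}\varphi_J-C\ln L\geq-C(u+\Delta)/L-C\ln L.
\]
This is~\eqref{e_coarse}, because $\ln L\leq\Delta/L$ for $d\geq3$.

\medskip\noindent\textbf{Step 2.} By~\eqref{e_coarse}, the point $n^*$ satisfies the assumptions of Proposition~\ref{p_local}. It follows that $F(n)\leq F(n^*)+C\Delta/L$. Inserting this into~\eqref{e_coarse}, we see that $n$ itself satisfies these assumptions. Hence
\[
Q(n\pm1)\geq e^{-C/L}Q(n)\qquad\text{for all }n\in\cI(\delta_0/2).
\]
Let $\delta=\delta_0/4$ and $n\in\cI(\delta)$. For $|u|\leq\delta L^d$, we obtain~\eqref{e_ratio} by applying this bound at each step from $n+u$ to $n$. For $|u|>\delta L^d$, it follows from $Q(n+u)\leq1\leq e^{CL^{d-1}}Q(n)$.
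\end{proof}

\subsection{Proof of Proposition~\ref{p_concave}}

For $i\in\Z/L\Z$, the planes $\{x_1=i\}$ and $\{x_1=i+L/2\}$ cut the torus into two open halves. Let
\[
N_i=2\,\#\{x:\sigma_x=-1,\ i<x_1<i+L/2\}+\#\{x:\sigma_x=-1,\ x_1\in\{i,i+L/2\}\}.
\]
This is the number of minus spins after one half has been reflected onto the other. We have
\begin{equation}\label{e_halves}
N_i+N_{i+L/2}=2N,\qquad|N_{i+1}-N_i|\leq\Delta.
\end{equation}
Given the spins on the two planes, $N_i$ and $N_{i+L/2}$ are independent and have the same law. Let $f_a$ be the conditional probability that $N_i=a$. Then
\[
\EE f_a^2=\mu(N_i=N_{i+L/2}=a)\leq Q(a).
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{e_reflect}
\mu(N=n,\ N_i=n+u')=\EE[f_{n+u'}f_{n-u'}]\leq\sqrt{Q(n+u')\,Q(n-u')}.
\end{equation}

It remains to find a suitable pair of planes. Since $W_\lambda$ is convex and symmetric, the area of its section at $x_1=t$ is an even function of $t$ and nonincreasing in $|t|$. It vanishes near $|t|=\frac12$. So the part of $W_\lambda$ in $\{|x_1|<\frac14\}$ has a volume $\lambda'>\lambda/2$. Put $c_0=m^*(2\lambda'-\lambda)/3$.

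The quantity $N_i-N$ is the difference between the numbers of minus spins in the two open halves. If $\dev(\sigma)\leq c_0$, then the half centered at the droplet gives $N_i-N\geq c_0L^d$, and the opposite half gives $N_{i+L/2}-N\leq-c_0L^d$. By~\eqref{e_halves}, for every $0\leq u\leq c_0L^d$ there is then an index $i$ with $N_i-N\in[u,u+\Delta]$.

By Lemma~\ref{l_exact}(b) there is $\delta_0\leq c_0$ such that $\mu_n(\dev(\sigma)\leq c_0)\geq\frac12$ for $n\in\cI(\delta_0)$. Summing~\eqref{e_reflect} over $i$ and $u'$ yields
\[
\tfrac12Q(n)\leq L(\Delta+1)\max_{u\leq u'\leq u+\Delta}\sqrt{Q(n+u')\,Q(n-u')}.
\]
Taking logarithms completes the proof. \qed

\subsection{Proof of Proposition~\ref{p_local}}

Since $L$ is even, the torus is bipartite. Call an even site \emph{free} if the spins of its neighbors sum to zero. Let $I$ be the number of free sites and $X$ the number of minus spins on them. Set
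\[
J=X-\lfloor I/2\rfloor,\qquad Y=N-J.
\]
Freeze the spins at all sites that are not free. This determines $I$ and $Y$, and leaves independent uniform spins on the free sites. Therefore
\begin{equation}\label{e_rep}
\mu(N=n,\ J=j,\ I=i)=\mu(Y=n-j,\ I=i)\,g_i(j),\qquad g_i(j)=2^{-i}\binom{i}{\lfloor i/2\rfloor+j}.
\end{equation}
The formula for the ratio of consecutive binomial coefficients gives
\begin{align}
g_i(j)&\leq Ce^{-cj^2/L^d}g_i(0)&&\text{for }i\leq L^d,\label{e_gauss}\\
g_i(j+u)&\geq\exp\big(-C|u|(|j|+|u|)/i\big)\,g_i(j)&&\text{for }|j|+|u|\leq i/4.\label{e_tilt}
\end{align}

By~\eqref{e_rep} and~\eqref{e_gauss}, we have $\mu(N=n,J=j)\leq Ce^{-cj^2/L^d}Q(n-j)$. Together with~\eqref{e_stable} this gives
\[
\mu_n(J=j)\leq C\exp\big(-cj^2/L^d+C_1(|j|+\Delta)/L\big).
\]
Hence there is $C_3=C_3(C_1)$ such that $\mu_n(|J|>C_3L^{d-1})\leq\exp(-L^{d-2})$.

Next, choose $cL^d$ even sites with disjoint sets of neighbors. Each of them is free with probability at least $c$, whatever the spins outside its set of neighbors. Thus $\mu(I<c_1L^d)\leq e^{-cL^d}$ for some $c_1>0$. Since $F(n)\leq C_1L^{d-1}$, the event
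\[
G=\{|J|\leq C_3L^{d-1},\ I\geq c_1L^d\}
\]
satisfies $\mu_n(G)\geq1-1/L$. For $|u|\leq\Delta$ we now use~\eqref{e_rep} twice and~\eqref{e_tilt} once:
\[
Q(n+u)\geq\sum_{i\geq c_1L^d}\ \sum_{|j|\leq C_3L^{d-1}}\mu(Y=n-j,\ I=i)\,g_i(j+u)\geq e^{-C_2|u|/L}\,\mu_n(G)\,Q(n).\tag*{\qed}
\]

\section{Proof of Theorem~\ref{t_density}}\label{s_density}

In this section $n\in\cI(\delta)$, with $\delta$ from Theorem~\ref{t_ratio}. Fix a sign $s$, a block $v_0\in\cZ^s$ and an integer $\rho$. We write
\[
\Lambda_\rho=v_0^{+\rho},\qquad Z_\rho=\text{the component of }v_0\text{ in }\cZ^s\cap\Lambda_\rho,\qquad A_\rho=\hull(Z_\rho)\subset\Lambda_\rho.
\]
The core estimate says that $Z_\rho$ cannot be attached to the rest of $\cZ^s$ by a thin neck.

\begin{proposition}\label{p_cut}
There are $r$, $K_1$ and $\theta,\eps_0>0$ such that the following holds with $\PP_n$-probability at least $1-L^{-2}$. For all $s$, all $v_0\in\cZ^s$ and all $10\leq\rho\leq\eps_0L$ with $|\partial A_\rho|\geq K_1\ln L$,
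\[
|\partial A_\rho\setminus\Lambda_{\rho-10}|\geq\theta\,|\partial A_\rho|.
\]
\end{proposition}

The second proposition turns a statement about blocks into one about the magnetization.

\begin{proposition}\label{p_convert}
For every $a>0$ there are $c>0$ and $K_2$ such that the following holds with $\PP_n$-probability at least $1-L^{-2}$. For all $s$, all sites $x$ and all $K_2\ln L\leq R\leq L/10$: if $B(x,R)$ contains a connected subset of $\cZ^s$ with at least $aR^d$ blocks, then $s\,M(x,R)\leq m^*-c$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t_density}]
Set $h=\lceil K_1\ln L\rceil$. We prove that the following holds with $\PP_n$-probability at least $1-1/L$, for suitable $c$ and $K$.
\begin{enumerate}
\item[(D)] If the block of $x$ lies in a connected subset of $\cZ^s$ of diameter at least $2h$, then $s\,M(x,R)\leq m^*-c$ for all $K\ln L\leq R\leq cL$.
\end{enumerate}
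Let $v_0$ be the block of $x$. For $\rho\geq h$ the set $Z_\rho$ has diameter at least $h$. So does the connected set $\partial A_\rho$, and hence $|\partial A_\rho|\geq h$. Since $\partial A_\rho\subset Z_\rho$ and $Z_{\rho-10}\subset Z_\rho\cap\Lambda_{\rho-10}$, Proposition~\ref{p_cut} and Lemma~\ref{l_hull} give
\[
|Z_\rho|-|Z_{\rho-10}|\geq\theta|\partial A_\rho|\geq\theta|Z_\rho|^\alpha\qquad\text{for }h\leq\rho\leq\eps_0L.
\]
By concavity, $|Z_\rho|^{1/d}-|Z_{\rho-10}|^{1/d}\geq\theta/d$. Summing, we get $|Z_\rho|\geq(\theta\rho/20d)^d$ for $2h\leq\rho\leq\eps_0L$. For $\rho=\lfloor R/3r\rfloor$ we have $[Z_\rho]\subset B(x,R)$. Thus (D) follows from Proposition~\ref{p_convert}.

Now let the cluster of $x$ have diameter at least $K\ln L$. By (B2), all blocks that it meets belong to $\cZ^s$ with $s=-\sigma_x$. They form a connected set, whose diameter is at least $2h$ if $K$ is large. So (D) applies.
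\end{proof}

\subsection{Proof of Proposition~\ref{p_cut}}\label{s_cut}

The idea is to cut the neck and then to resample the part that has been cut off. We begin with the resampling. For a set $A$ of blocks, consider the graph of the open edges outside $E(A)$. A \emph{bridge} is a component of this graph that meets both $[A]$ and the complement of $[A^{+3}]$.

\begin{lemma}[Peierls estimate for the ce]\label{l_peierls}
Let $S^{+2}\subset A$, $b\geq0$ and $s=\pm1$. Let $G$ be the event that all blocks of $S$ are bad, that there are at most $b$ bridges, and that all bridges have spin $s$. Then, with $V=|[A^{+3}]|$,
\[
\PP_n(G)\leq3L^d\,2^b\,q^{|S|}\exp(CV/L).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l_peierls}]
Let $s=+1$. For $s=-1$ one counts plus spins instead of minus spins. Let $N'$ be the number of minus spins outside $[A^{+3}]$ whose cluster does not meet $[A]$. Every other site outside $[A^{+3}]$ belongs to a bridge. So if all bridges have spin $+1$, then $0\leq N-N'\leq V$.

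Let $H$ be the event that there are at most $b$ bridges and that $n-V\leq N'\leq n$. It is determined by the edges outside $E(A)$ and the spins of the clusters that do not meet $[A]$. Given these edges, those spins are independent of the edges in $E(A)$. By (B3),
\[
\PP(G,\ N=n)\leq q^{|S|}\,\PP(H).
\]
On $H$, given $\omega$ and the spins of the clusters that do not meet $[A]$, all bridges have spin $+1$ with probability at least $2^{-b}$. In that case $|N-n|\leq V$. Hence
\[
\PP(H)\leq2^b\sum_{|u|\leq V}Q(n+u),
\]
and Theorem~\ref{t_ratio} completes the proof.
\end{proof}

We turn to the proposition. Let $\theta\leq\frac12$ and $\eps_0\leq1/(100r)$. Suppose that the conclusion fails for some $s$, $v_0$ and $\rho$. Write $A=A_\rho$ and $k=|\partial A|$, so that
\[
k\geq K_1\ln L,\qquad|\partial A\setminus\Lambda_{\rho-10}|<\theta k.
\]
By Lemma~\ref{l_hull}, a block of $A^{+1}\setminus A$ is adjacent to $Z_\rho$. If it lies in $\Lambda_\rho$, it cannot belong to $\cZ^s$. Therefore
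\begin{equation}\label{e_layer}
\text{every block of }(A^{+1}\setminus A)\cap\Lambda_\rho\text{ is clean with spin }s.
\end{equation}

\noindent\textbf{Step 1.} We find many bad blocks. Let $v\in\partial A\cap\Lambda_{\rho-10}$. By~\eqref{e_layer} it is adjacent to a clean block with spin $s$. Since $v\in\cZ^s$, (B1) shows that $v$ is dirty. So there is a bad block $z\in v^{+2}$. The set $z^{+2}$ is dirty and connected, lies in $\Lambda_\rho$, and contains $v$. Hence $z^{+2}\subset Z_\rho\subset A$. The set $S$ of all these blocks $z$ satisfies
\begin{equation}\label{e_S}
S\subset(\partial A)^{+2},\qquad S^{+2}\subset A,\qquad|S|\geq5^{-d}k/2.
\end{equation}

\noindent\textbf{Step 2.} We cut the neck. Let $\Sigma$ be the set of blocks at distance exactly $2$ from $A$, and let $\Xi=\Sigma\setminus\Lambda_{\rho-8}$. Each block of $\Sigma$ is within distance $2$ of $\partial A$. Thus
\[
|\Sigma|\leq5^dk,\qquad|\Xi|\leq5^d\theta k.
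\]
By~\eqref{e_layer}, the blocks of $\Sigma\setminus\Xi$ are good with spin $s$. Let $\tilde\omega$ be obtained from $\omega$ by closing all edges with an endpoint in $[\Xi]$. We leave the spins unchanged. The blocks of $S$ remain bad in $\tilde\omega$.

Consider a bridge of $\tilde\omega$. It passes through a site $y$ of some block $v\in\Sigma$, and $v\notin\Xi$ because $y$ has an open edge. From $y$ it continues to $[A]$, so it contains a path from $y$ inside $[v^{+1}]$ of diameter at least $r/2$. In $\omega$ this path belongs to the giant of $v$. Hence the bridge has spin $s$.

If $v$ is not adjacent to $\Xi$, then no edge inside $[v^{+1}]$ has been closed or lies in $E(A)$. In this case the bridge contains the whole giant of $v$, so at most one bridge arises from $v$. Each of the remaining blocks $v$ gives rise to at most $(r+1)^d$ bridges. So the number of bridges of $\tilde\omega$ is at most
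\[
b=5^dk+15^d(r+1)^d\theta k.
\]
We have shown that $(\sigma,\tilde\omega)$ belongs to the event $G$ of Lemma~\ref{l_peierls}.

\medskip\noindent\textbf{Step 3.} We sum over all possibilities. Fix $s$, $v_0$, $\rho$, $A$ and $S$; they determine $\Xi$. Given $\sigma$, the edges are independent, and each is closed with probability at least $e^{-2\beta}$. Therefore
\[
\PP_n\big((\sigma,\tilde\omega)\in G\big)\leq\exp\big(4d\beta(r+1)^d|\Xi|\big)\,\PP_n(G).
\]
By Lemma~\ref{l_hull},
\[
|A|\leq|A|^{1/d}k\leq3\eps_0Lk,\qquad\text{so that}\qquad V/L\leq3\cdot7^d(r+1)^d\eps_0k.
\]
Lemma~\ref{l_peierls} and~\eqref{e_S} now give
\[
\PP_n\big((\sigma,\tilde\omega)\in G\big)\leq3L^d\Big(2^{5^d}q^{5^{-d}/2}\,e^{C_r(\theta+\eps_0)}\Big)^k,
\]
where $C_r$ depends on $r$ but not on $\theta$ or $\eps_0$. For given $k$ there are at most $2L^{d+1}$ choices of $(s,v_0,\rho)$, at most $L^de^{c_dk}$ choices of $A$, and at most $2^{5^dk}$ choices of $S$.

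We first fix $r$ such that~\eqref{e_dirty} holds and $e^{c_d}4^{5^d}q^{5^{-d}/2}\leq e^{-2}$. Then we fix $\theta$ and $\eps_0$ such that $C_r(\theta+\eps_0)\leq1$. The probability of failure is at most
\[
6L^{3d+1}\sum_{k\geq K_1\ln L}e^{-k},
\]
which is less than $L^{-2}$ for $K_1=3d+4$. \qed

\subsection{Proof of Proposition~\ref{p_convert}}

We first show that the two ensembles are locally comparable up to a surface term.

\begin{lemma}\label{l_compare}
Let $G$ be an event that depends only on the spins and edges in a cube $B$ of side $t\leq L/2$. Then $\PP_n(G)\leq\exp(Ct^{d-1})\,\PP(G)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l_compare}]
Let $\tilde\PP$ be the Edwards--Sokal measure of the graph in which the edges between $B$ and its complement are deleted. On the spins and the remaining edges, $\PP$ and $\tilde\PP$ agree up to factors $\exp(\pm Ct^{d-1})$. Under $\tilde\PP$, the event $G$ is independent of the number $N'$ of minus spins outside $B$. Hence
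\begin{align*}
\PP(G,\ N=n)&\leq e^{Ct^{d-1}}\,\tilde\PP(G)\,\tilde\PP(n-t^d\leq N'\leq n)\\
&\leq e^{3Ct^{d-1}}\,\PP(G)\sum_{|u|\leq t^d}Q(n+u).
\end{align*}
Now apply Theorem~\ref{t_ratio} and use $t^d/L\leq t^{d-1}$.
\end{proof}

For given $s$, $x$ and $R$, the failure of the proposition is an event in $B(x,2R)$. By Lemma~\ref{l_compare} and a union bound, it suffices to show that its $\PP$-probability is at most $e^{-cR^d}$ for large $R$.

Let $\eps>0$ be small, take $\ell$ from Lemma~\ref{l_pisztora}, let $t$ be a large constant, and set $h_0=\lfloor\sqrt t\rfloor$. Up to a fraction $O(t/R)$, tile $B(x,R)$ by cubes $D$ of side $t$. Call $D$ \emph{regular} if:
\begin{enumerate}
\item[(i)] No $h_0$-long dirty component comes within $t$ sites of $D$.
\item[(ii)] The restriction of $\omega$ to $D$ has the properties (a) and (b) of Lemma~\ref{l_pisztora}.
\item[(iii)] The sum of the spins over the clusters that lie in the interior of $D$ and have at most $\ell$ sites is at most $\eps|D|$ in absolute value.
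\end{enumerate}
Conditions (i) and (ii) depend only on the edges within distance $2t$ of $D$. By~\eqref{e_dirty} and Lemma~\ref{l_pisztora}, they hold with probability tending to one as $t\to\infty$, uniformly in the edges at distance more than $3t$. Given $\omega$, the conditions (iii) are independent for different cubes. By Chebyshev's inequality each fails with probability at most $\ell/(\eps^2|D|)$. Splitting the cubes into $c_d$ well separated families, we conclude for large $t$ that
\begin{equation}\label{e_regular}
\PP(\text{more than a fraction }\eps\text{ of the cubes is not regular})\leq e^{-cR^d}.
\end{equation}

For a regular cube $D$, let $s_D$ be the spin of the cluster that touches all faces. By (ii) and (iii), the average spin in $D$ is within $4\eps$ of $s_Dm^*$.

Let $Z\subset\cZ^s$ be a connected set of at least $aR^d$ blocks in $B(x,R)$. We claim that $s_D=-s$ for every regular cube $D$ that meets $[Z]$. Indeed, $Z$ has a connected subset of diameter $h_0$ that meets $D$. By (i) and Lemma~\ref{l_sea}(a), this subset contains a block $v$ of the $h_0$-sea. This block is clean and lies in $\cZ^s$, so its spin is $-s$. For the same reason, the cluster that touches all faces of $D$ meets a block $v'$ of the $h_0$-sea, and by (B2) the spin of $v'$ is $s_D$. By (i) and Lemma~\ref{l_sea}(b), $v$ and $v'$ have the same cluster. This proves the claim.

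The set $[Z]$ meets a fraction $a'>0$ of the cubes, where $a'$ depends only on $a$, $r$ and $d$. Outside the event in~\eqref{e_regular} we get
\[
s\,M(x,R)\leq m^*-2m^*a'+10\eps+O(t/R).
\]
Choosing $\eps=m^*a'/10$ completes the proof. \qed

\section{Proof of Theorem~\ref{t_hausdorff} and Theorem~\ref{t_contour}}\label{s_shape}

\begin{proof}[Proof of Theorem~\ref{t_hausdorff}]
Let $c$, $K$ and $h$ be as in (D), and let $\eps$ be small. Call a cluster \emph{large} if its diameter is at least $K\ln L$. By Lemma~\ref{l_exact}(b), with probability tending to one both (D) and $\dev(\sigma)\leq c\eps^d/4$ hold. Let $W$ be a translate of $W_\lambda$ at which $\dev(\sigma)$ is attained, and set
\[
U^+_\eps=\{x:\dist(x/L,W)\geq\eps\},\qquad U^-_\eps=\{x:\dist(x/L,\T\setminus W)\geq\eps\}.
\]
For $x\in U_\eps^s$ and $R=\lfloor\eps L/2\rfloor$ we have $s\,M(x,R)>m^*-c$. By (D),
\begin{equation}\label{e_none}
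\text{no connected subset of }\cZ^s\text{ of diameter at least }2h\text{ meets }U^s_\eps.
\end{equation}
In particular, $U_\eps^s$ meets no $2h$-long dirty component and no large cluster with spin $-s$.

The body $W$ is convex and fits into an open unit cube. Therefore any two sites of $U^s_{2\eps}$ are joined by a lattice path in $U^s_{3\eps/2}$. By Lemma~\ref{l_sea}(a), each site of $U^s_{2\eps}$ is within distance $C\ln L$ of a block of the $2h$-sea, and each large cluster through such a site meets a block of the $2h$-sea within that distance. By Lemma~\ref{l_sea}(b), all these blocks have the same cluster, which we call $\mathcal C^s$.

Thus $\mathcal C^s$ passes within distance $C\ln L$ of every site of $U^s_{2\eps}$, and by (B2) it is the only large cluster that meets $U^s_{2\eps}$. By~\eqref{e_none} it has spin $s$ and avoids $U_\eps^{-s}$. Every point of $W$ is within distance $C\eps$ of $U^-_{2\eps}/L$, and every point of $\T\setminus W$ is within distance $C\eps$ of $U^+_{2\eps}/L$. This proves the theorem with $C\eps$ in place of $\eps$.
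\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_contour}]
Add a further requirement for a block $v$ to be good: the plaquettes dual to the closed edges inside $[v^{+1}]$ form no connected set of diameter at least $r/2$. Given all other edges, an edge is closed with $\PP$-probability at most $2e^{-2\beta}$. So (B3) remains true if $\beta\geq\beta_0(d)$, and all the arguments above apply without change. We keep the notation of the previous proof. Call a contour \emph{large} if its diameter is at least $K\ln L$.

\medskip\noindent\textbf{Step 1.} Location. The plaquettes of a contour are dual to closed edges. Hence the blocks along a large contour are bad, and for large $K$ they form a connected set of diameter at least $2h$. By~\eqref{e_none}, every large contour lies within distance $2\eps L$ of $L\,\partial W$.

In particular no contour winds around the torus. So every contour $\gamma$ is dual to the edge boundary of a set $D(\gamma)$ of sites in its convex hull, and flipping the spins in $D(\gamma)$ erases $\gamma$. If $\gamma$ is large, then $D(\gamma)$ avoids $U^+_{3\eps}$, and it either contains or avoids $U^-_{3\eps}$.

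\medskip\noindent\textbf{Step 2.} Existence. Take $x\in\mathcal C^-\cap U^-_{3\eps}$ and $y\in\mathcal C^+\cap U^+_{3\eps}$. Since $\sigma_x\neq\sigma_y$, some set $D(\gamma)$ contains exactly one of these two sites. It then contains the whole cluster of that site, so $\gamma$ is large. Consequently $\gamma$ separates $U^-_{3\eps}$ from $U^+_{3\eps}$. Together with Step 1 this gives $d_H(\gamma/L,\partial W)\leq C\eps$.

\medskip\noindent\textbf{Step 3.} Uniqueness. Suppose that there are two large contours $\gamma$ and $\gamma'$. Then one of the sets $D(\gamma)$, $D(\gamma')$ and $D(\gamma)\triangle D(\gamma')$ avoids both $U^-_{3\eps}$ and $U^+_{3\eps}$. Call it $D$. Its edge boundary consists of one or two large contours, with $k\geq K\ln L$ plaquettes in total. Since $|D|\leq C\eps L^d$, the isoperimetric inequality gives
\[
|D|\leq|D|^{1/d}k\leq C\eps^{1/d}Lk.
\]
Flipping $D$ multiplies the weight of the configuration by $e^{2\beta k}$ and changes $N$ by at most $|D|$. By Theorem~\ref{t_ratio}, a given $D$ therefore occurs with $\mu_n$-probability at most
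\[
e^{-2\beta k}\sum_{|u|\leq|D|}\frac{Q(n+u)}{Q(n)}\leq3L^d\exp\big(-2\beta k+C\eps^{1/d}k\big).
\]
For given $k$ there are at most $L^{2d}e^{c_dk}$ such sets. Take $2\beta_0\geq c_d+2$, and $\eps$ so small that $C\eps^{1/d}\leq1$. The total probability is at most $3L^{3d}\sum_{k\geq K\ln L}e^{-k}$, which tends to zero for $K>3d$.
\end{proof}

\begin{thebibliography}{GPPS26}

\bibitem[BCK03]{BCK03} M.~Biskup, L.~Chayes and R.~Koteck\'y. Critical region for droplet formation in the two-dimensional Ising model. \emph{Comm. Math. Phys.} 242 (2003), 137--183.

\bibitem[BIV00]{BIV00} T.~Bodineau, D.~Ioffe and Y.~Velenik. Rigorous probabilistic analysis of equilibrium crystal shapes. \emph{J. Math. Phys.} 41 (2000), 1033--1098.

\bibitem[Bod99]{Bod99} T.~Bodineau. The Wulff construction in three and more dimensions. \emph{Comm. Math. Phys.} 207 (1999), 197--229.

\bibitem[Bod05]{Bod05} T.~Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132 (2005), 83--118.

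\bibitem[Bod06]{Bod06} T.~Bodineau. Translation invariant Gibbs states for the Ising model. \emph{Probab. Theory Related Fields} 135 (2006), 153--168.

\bibitem[BSS05]{BSS05} T.~Bodineau, R.~H. Schonmann and S.~Shlosman. 3D crystal: how flat its flat facets are? \emph{Comm. Math. Phys.} 255 (2005), 747--766.

\bibitem[CC95]{CC95} L.~A. Caffarelli and A.~C\'ordoba. Uniform convergence of a singular perturbation problem. \emph{Comm. Pure Appl. Math.} 48 (1995), 1--12.

\bibitem[Cer00]{Cer00} R.~Cerf. Large deviations for three dimensional supercritical percolation. \emph{Ast\'erisque} 267 (2000).

\bibitem[Cer06]{Cer06} R.~Cerf. \emph{The Wulff crystal in Ising and percolation models}. Lecture Notes in Math. 1878, Springer, 2006.

\bibitem[CP00]{CP00} R.~Cerf and \'A.~Pisztora. On the Wulff crystal in the Ising model. \emph{Ann. Probab.} 28 (2000), 947--1017.

\bibitem[DGR20]{DGR20} H.~Duminil-Copin, S.~Goswami and A.~Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Comm. Math. Phys.} 374 (2020), 891--921.

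\bibitem[DKS92]{DKS92} R.~Dobrushin, R.~Koteck\'y and S.~Shlosman. \emph{Wulff construction: a global shape from local interaction}. Transl. Math. Monogr. 104, Amer. Math. Soc., 1992.

\bibitem[DP96]{DP96} J.-D. Deuschel and \'A.~Pisztora. Surface order large deviations for high-density percolation. \emph{Probab. Theory Related Fields} 104 (1996), 467--482.

\bibitem[DT77]{DT77} R.~L. Dobrushin and B.~Tirozzi. The central limit theorem and the problem of equivalence of ensembles. \emph{Comm. Math. Phys.} 54 (1977), 173--192.

\bibitem[FILS78]{FILS78} J.~Fr\"ohlich, R.~Israel, E.~H. Lieb and B.~Simon. Phase transitions and reflection positivity I. \emph{Comm. Math. Phys.} 62 (1978), 1--34.

\bibitem[GMT83]{GMT83} E.~Gonzalez, U.~Massari and I.~Tamanini. On the regularity of boundaries of sets minimizing perimeter with a volume constraint. \emph{Indiana Univ. Math. J.} 32 (1983), 25--37.

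\bibitem[GPPS26]{GPPS26} T.~S. Gunaratnam, C.~Panagiotis, R.~Panis and F.~Severo. Supercritical sharpness for Ising double random currents. arXiv:2610.20583, 2026.

\bibitem[Gri06]{Gri06} G.~Grimmett. \emph{The random-cluster model}. Springer, 2006.

\bibitem[Hut97]{Hut97} M.~Hutchings. The structure of area-minimizing double bubbles. \emph{J. Geom. Anal.} 7 (1997), 285--304.

\bibitem[IS98]{IS98} D.~Ioffe and R.~H. Schonmann. Dobrushin--Koteck\'y--Shlosman theorem up to the critical temperature. \emph{Comm. Math. Phys.} 199 (1998), 117--167.

\bibitem[KM19]{KM19} Y.~Kwon and G.~Menz. Decay of correlations and uniqueness of the infinite-volume Gibbs measure of the canonical ensemble of 1d-lattice systems. \emph{J. Stat. Phys.} 176 (2019), 836--872.

\bibitem[Mag12]{Mag12} F.~Maggi. \emph{Sets of finite perimeter and geometric variational problems}. Cambridge University Press, 2012.

\bibitem[MS67]{MS67} R.~A. Minlos and Ya.~G. Sinai. The phenomenon of ``phase separation'' at low temperatures in some lattice models of a gas I. \emph{Math. USSR-Sb.} 2 (1967), 335--395.

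\bibitem[Pfi91]{Pfi91} C.-E. Pfister. Large deviations and phase separation in the two-dimensional Ising model. \emph{Helv. Phys. Acta} 64 (1991), 953--1054.

\bibitem[Pis96]{Pis96} \'A.~Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104 (1996), 427--466.

\bibitem[Tim13]{Tim13} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013), 475--480.

\end{thebibliography}

\end{document}
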